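\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title[Schur functions in infinitely many variables]
{Symplectic and Orthogonal Schur Functions in Infinitely Many Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The skew Schur functions of types A, B, C and D, evaluated at a sequence of
positive numbers $x_1,x_2,\dots$, define a weighted Gelfand--Tsetlin graph. We
determine the boundary of this graph for every sequence and all four types.
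Equivalently, we classify the Gibbs measures on infinite Gelfand--Tsetlin
patterns with arbitrary weights. The answer was known for constant and for
geometric sequences. We show that there are exactly two regimes. If
$\sum_t\min(x_t,x_t^{-1})$ diverges, the extreme points are multiplicative and
are given by Edrei--Voiculescu functions. If it converges, they are indexed by
monotone sequences of integers and are the limits of normalized characters
along these sequences.
\end{abstract}

\subjclass[2020]{05E05; 22E66; 60C05}
\maketitle

\section{Introduction}

Let $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ be a sequence of integers. The
characters of the four series of classical groups are the bialternants
\begin{align}
&{\rm s}_\lambda(z_1,\dots,z_n)
=\frac{\det\big(z_i^{\lambda_j+n-j}\big)_{i,j=1}^n}{\prod_{i<j}(z_i-z_j)},
\label{e:A}\\
&\chi_\lambda(z_1,\dots,z_n)
=\frac{\det\big(p_{\lambda_j+n-j}(z_i)\big)_{i,j=1}^n}
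{\prod_{i<j}\big(y(z_i)-y(z_j)\big)},\qquad y(z)=z+z^{-1}-2.\label{e:BCD}
\end{align}
In \eqref{e:BCD} we require $\lambda_n\ge0$, we put $p_0=1$, and for $l\ge1$
the function $p_l(z)$ is
\[
\frac{z^{l+1/2}-z^{-l-1/2}}{z^{1/2}-z^{-1/2}}\ \ (\text{type B}),\qquad
\frac{z^{l+1}-z^{-l-1}}{z-z^{-1}}\ \ (\text{type C}),\qquad
z^l+z^{-l}\ \ (\text{type D}).
\]
These choices give the characters ${\rm so}_\lambda$, ${\rm sp}_\lambda$ and
${\rm o}_\lambda$ of ${\rm SO}(2n+1)$, ${\rm Sp}(2n)$ and ${\rm O}(2n)$. We
refer to \eqref{e:A} as type A and denote it by $\chi_\lambda$ as well. In
each type the skew functions are determined by the general branching rule
\begin{equation}\label{e:branch}
\chi_\lambda(z_1,\dots,z_n)=\sum_{\mu=(\mu_1,\dots,\mu_k)}
\chi_\mu(z_1,\dots,z_k)\,\chi_{\lambda/\mu}(z_{k+1},\dots,z_n).
\end{equation}

The symplectic and orthogonal skew functions go back to Koike and
Terada~\cite{KT}. Jing, Li and Wang~\cite{JLW} realized them in types C and D as
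matrix coefficients of a half vertex operator, and derived their Jacobi--Trudi
identities and Gelfand--Tsetlin patterns. One of their motives was the passage
to infinitely many variables. This passage has an algebraic side, where the
variables are formal, and an analytic side, where one fixes positive numbers
$x_1,x_2,\dots$ and asks for all positive limits. We study the analytic side,
which is a basic problem of asymptotic representation theory.

A \emph{coherent system} with weights $x_1,x_2,\dots$ is a sequence of series
\[
\Phi_N(z_1,\dots,z_N)=\sum_{\lambda=(\lambda_1,\dots,\lambda_N)}
\varphi_N(\lambda)\chi_\lambda(z_1,\dots,z_N),\qquad \varphi_N(\lambda)\ge0,
\]
such that $\Phi_0=1$ and
$\Phi_{N+1}(z_1,\dots,z_N,x_{N+1})=\Phi_N(z_1,\dots,z_N)$. It is a positive
symmetric function of infinitely many variables, normalized at the point
$(x_1,x_2,\dots)$. It is also the same thing as a Gibbs measure on infinite
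Gelfand--Tsetlin patterns in which the $t$th step has weight
$\chi_{\lambda/\mu}(x_t)$. Coherent systems form a simplex, whose set of
extreme points is the \emph{boundary} of the weighted Gelfand--Tsetlin graph.

To our knowledge, the boundary has been computed for two kinds of sequences.
For $x_t\equiv1$ it describes the extreme characters of the infinite classical
groups. These were found by Edrei, Voiculescu, Vershik--Kerov and
Boyer~\cite{Ed,Vo,VK,Bo1} in type A, and by Boyer and
Okounkov--Olshanski~\cite{Bo2,OO} in the other types. They are multiplicative
and depend on continuous parameters. For geometric progressions the boundary
was found by Gorin~\cite{Go} in type A, and by Cuenca and Gorin~\cite{CG} for
two-sided progressions and in types B, C, D. There it consists of monotone
integer sequences. Other proofs of some of these results are given
in~\cite{BO,GP,Pe}. These works use either the symmetry of equal weights or
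explicit formulas for characters at a principal specialization, and neither is
available at a general point.

The \emph{aim of this paper} is to determine the boundary for every sequence of
positive weights, in all four types. We prove that it is governed by the series
\begin{equation}\label{e:series}
\sum_{t\ge1}\eta_t,\qquad \eta_t=\min\big(x_t,x_t^{-1}\big).
\end{equation}
If \eqref{e:series} diverges, the extreme systems are exactly
\[
\Phi_N(z_1,\dots,z_N)=\prod_{i=1}^N\frac{g(z_i)}{g(x_i)},
\]
where $g$ runs over the functions of the classical theory that are finite at
every $x_t$ (see Theorem~\ref{th:div}). If \eqref{e:series} converges, they are
indexed by weakly increasing integer sequences $\nu$ and are given by
\[
\Phi_N(z_1,\dots,z_N)=\lim_{n\to\infty}
\frac{\chi_{\nu^{[n]}}(z_1,\dots,z_N,x_{N+1},\dots,x_n)}
{\chi_{\nu^{[n]}}(x_1,\dots,x_n)},
\]
where $\nu^{[n]}$ consists of $n$ consecutive terms of $\nu$ (see
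Theorem~\ref{th:conv}). The two known answers are therefore the only possible
ones. For $x_t=t^p$ with $p\ge0$, the first holds when $p\le1$ and the second
when $p>1$. For patterns of type A with a single column, the problem reduces to
de Finetti's theorem for weighted exchangeable sequences of zeros and ones,
where the condition \eqref{e:series} is already known~\cite{BCRT}.

We use the classification for $x_t\equiv1$ as an input, and replace explicit
formulas by inequalities. In type A the weights of a random pattern are
negatively correlated, and homogeneity bounds the sum of their covariances. A
Wronskian identity shows that a failure of multiplicativity contributes at
least a constant times $\eta_t$ to the $t$th covariance, which is impossible
when \eqref{e:series} diverges. In types B, C, D the covariances have no fixed
sign. There we expand the skew functions in ordinary Schur functions of the
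variables $y(z_i)$ and transfer the result from type A. When \eqref{e:series}
converges, the Gelfand--Tsetlin formulas of~\cite{JLW} show that the parts of
a random pattern freeze, and the same Wronskian identity shows that their
limits determine the measure.

Section~\ref{s2} collects the branching formulas and the general facts on
coherent systems. Section~\ref{s3} proves four inequalities for (symplectic and
orthogonal) Schur functions. Section~\ref{s4} treats the divergent case and
Section~\ref{s5} the convergent case.

\section{Preliminaries}\label{s2}

Let $\V_n$ be the set of integer sequences
$\lambda=(\lambda_1\ge\dots\ge\lambda_n)$, with $\lambda_n\ge0$ in types
B, C, D. We write $|\lambda|=\sum_j\lambda_j$. In type D, $\chi_\lambda$ is the
sum of two irreducible characters of ${\rm SO}(2n)$ if $\lambda_n>0$, and is
irreducible otherwise. All $\chi_\lambda$ and $\chi_{\lambda/\mu}$ are symmetric
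Laurent polynomials with nonnegative coefficients. In types B, C, D they are
invariant under $z_i\mapsto z_i^{-1}$, and hence increase with each
$z_i\in[1,\infty)$. \emph{In these types we assume from now on that
$x_t\ge1$}, which is no loss of generality.

The skew functions in one variable are as follows. See
\cite[Lemmas 4.1, 4.4 and 4.5]{JLW} for types A, C, D and~\cite{Ts} for type B.

\begin{Lemma}\label{le:one}
Let $\lambda\in\V_n$ and $\mu\in\V_{n-1}$. In type A,
$\chi_{\lambda/\mu}(z)=z^{|\lambda|-|\mu|}$ if
$\lambda_j\ge\mu_j\ge\lambda_{j+1}$ for all $j$, and it is zero otherwise. In
types B, C, D put $\mu_0=\infty$, $\mu_n=\lambda_{n+1}=0$ and
\[
a_j=\min(\lambda_j,\mu_{j-1})-\max(\lambda_{j+1},\mu_j),\qquad 1\le j\le n.
\]
Then $\chi_{\lambda/\mu}(z)=0$ unless all $a_j\ge0$, in which case
\begin{equation}\label{e:one}
\chi_{\lambda/\mu}(z)=\kappa\,p_{a_n}(z)\prod_{j=1}^{n-1}
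\big(z^{a_j}+z^{a_j-2}+\dots+z^{-a_j}\big).
\end{equation}
Here $\kappa=2$ in type D when $\lambda_n>0=\mu_{n-1}$, and $\kappa=1$
otherwise.
\end{Lemma}

We regard $\kappa p_{a_n}$ as the $n$th factor of \eqref{e:one}. For $z\ge2$
the $j$th factor lies between $z^{a_j}$ and $2z^{a_j}$. The degree of
\eqref{e:one} is
\begin{equation}\label{e:deg}
\sum_{j=1}^na_j=\lambda_1-\sum_{j=1}^{n-1}|\lambda_{j+1}-\mu_j|.
\end{equation}

In terms of its coefficients, a coherent system is a nonnegative solution of
\begin{equation}\label{e:harm}
\varphi_N(\mu)=\sum_{\lambda\in\V_{N+1}}
\chi_{\lambda/\mu}(x_{N+1})\varphi_{N+1}(\lambda),\qquad
\varphi_0(\varnothing)=1.
\end{equation}
We view $\Phi_N$ as a Laurent series with nonnegative coefficients. It
determines $\varphi_N$, as one sees on multiplying by the Weyl denominator.
The numbers $M_N(\lambda)=\varphi_N(\lambda)\chi_\lambda(x_1,\dots,x_N)$ form a
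probability measure on $\V_N$. For $\lambda\in\V_n$, $\mu\in\V_N$ and
$z=(z_1,\dots,z_N)$ with $N\le n$, put
\begin{align*}
&\Lambda^n_N(\lambda,\mu)=\frac{\chi_\mu(x_1,\dots,x_N)
\chi_{\lambda/\mu}(x_{N+1},\dots,x_n)}{\chi_\lambda(x_1,\dots,x_n)},\\
&F_\lambda(z)=\frac{\chi_\lambda(z_1,\dots,z_N,x_{N+1},\dots,x_n)}
{\chi_\lambda(x_1,\dots,x_n)}
=\sum_{\mu\in\V_N}\Lambda^n_N(\lambda,\mu)
\frac{\chi_\mu(z)}{\chi_\mu(x_1,\dots,x_N)}.
\end{align*}
The $\Lambda^n_N$ are stochastic matrices with
$\Lambda^n_m\Lambda^m_N=\Lambda^n_N$, and \eqref{e:harm} says that
$M_n\Lambda^n_N=M_N$. So a coherent system defines a \emph{random pattern}
$(\lambda^{(n)})_{n\ge0}$. This is the Markov chain in which $\lambda^{(n)}$
has law $M_n$ and the backward transition matrices are $\Lambda^n_{n-1}$. The
following facts hold for any such chain of countable sets. Part~(i) comes from
the reverse martingale theorem; for part~(ii) see \cite[Section~9]{Ol}.

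\begin{Lemma}\label{le:general}
{\rm(i)} If a coherent system is extreme, then its random pattern has trivial
tail $\sigma$-field, and almost surely
$\Lambda^n_N(\lambda^{(n)},\cdot)\to M_N$ in total variation for every $N$.

{\rm(ii)} Every coherent system is the barycenter of a unique probability
measure on the set of extreme systems.
\end{Lemma}

\begin{Lemma}\label{le:limit}
Suppose that $\lambda(n)\in\V_n$ and $\Lambda^n_N(\lambda(n),\cdot)\to M_N$ in
total variation, as $n\to\infty$ along some subsequence. Then
$\liminf F_{\lambda(n)}(z)>0$ for all $z\in(0,\infty)^N$. If
$F_{\lambda(n)}$ is pointwise bounded on an open set $U\subset(0,\infty)^N$,
then $F_{\lambda(n)}\to\Phi_N$ locally uniformly on
$\{z\in\mathbb C^N\colon(|z_1|,\dots,|z_N|)\in U\}$.
\end{Lemma}

\begin{proof}
For the first claim keep one term $\mu$ with $M_N(\mu)>0$ in the sum for
$F_{\lambda(n)}$. The coefficient of $z^w$ in
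$\chi_\mu(z)/\chi_\mu(x_1,\dots,x_N)$ is at most $x^{-w}$ for every $\mu$.
Hence the Laurent coefficients of $F_{\lambda(n)}$ converge to those of
$\Phi_N$. They are nonnegative, so bounds at the vertices of a box in $U$
dominate the series geometrically on any smaller box.
\end{proof}

A coherent system is \emph{multiplicative} if
\begin{equation}\label{e:mult}
\Phi_N(z_1,\dots,z_N)=\prod_{i=1}^N\frac{g(z_i)}{g(x_i)}\qquad\text{for all }N,
\end{equation}
for a nonzero Laurent series $g$ with nonnegative coefficients that is finite at
every $x_t$. We identify $g$ with its positive multiples. It is enough that
$\Phi_N$ be proportional to a product $h_N(z_1)\cdots h_N(z_N)$ for infinitely
many $N$, because coherence then makes each $h_N$ proportional to $\Phi_1$.

In type A let $\cP$ be the set of functions
\[
g(z)=z^k\,{\rm e}^{\gamma^+z+\gamma^-/z}\prod_{i\ge1}
\frac{(1+\beta_i^+z)(1+\beta_i^-/z)}{(1-\alpha_i^+z)(1-\alpha_i^-/z)},
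\qquad k\in\mathbb Z,\quad \alpha_i^+\alpha_j^-<1,
\]
expanded in the annulus $\max\alpha^-_i<|z|<1/\max\alpha^+_i$. In types B, C, D
let $\cP$ be the set of functions
\[
g(z)={\rm e}^{\gamma y(z)}\prod_{i\ge1}
\frac{1+\beta_iy(z)}{1-\alpha_iy(z)},\qquad \beta_i\le\tfrac14,
\]
expanded near the unit circle. In both cases all Greek parameters are
nonnegative and have finite sum. The series $g$ is finite at $x_t$ if and only
if $\alpha_i^-<x_t<1/\alpha_i^+$, respectively $\alpha_iy(x_t)<1$, for all $i$.

\begin{Theorem}[\cite{Ed,Vo,VK,Bo1} in type A, \cite{Bo2,OO} in types B, C, D]
\label{th:classical}
For $x_t\equiv1$, the extreme systems are exactly the systems \eqref{e:mult}
with $g\in\cP$ and $g(1)<\infty$.
\end{Theorem}

\begin{Lemma}\label{le:mult}
Let the weights be arbitrary.

{\rm(i)} If all extreme systems are multiplicative, then all multiplicative
systems are extreme.

{\rm(ii)} The multiplicative systems are exactly the systems \eqref{e:mult}
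with $g\in\cP$ and $g(x_t)<\infty$ for all $t$.
\end{Lemma}

\begin{proof}
(i) Write the system of $g$ as a mixture of extreme systems, given by a random
series $h$. Let $\xi_k$ be the coefficient of $z^k$ in $h(z)/h(x_1)$, and let
$r=h(x_1)/h(x_2)$. Let $\xi_k^0$ and $r^0$ be the same quantities for $g$.
Comparing the series $\Phi_2$ gives $\E[r\xi_k\xi_l]=r^0\xi_k^0\xi_l^0$. Since
$\sum_l\xi_lx_1^l=1$, we also get $\E[r\xi_k]=r^0\xi_k^0$ and $\E[r]=r^0$.
Therefore $\E[r(\xi_k-\xi_k^0)^2]=0$, and $h$ is almost surely proportional to
$g$.

(ii) Formula \eqref{e:mult} defines a coherent system if and only if all
$g(x_t)$ are finite and each product $g(z_1)\cdots g(z_N)$ is a nonnegative
combination of the $\chi_\lambda$. The second condition does not involve the
weights. By Theorem~\ref{th:classical} and (i), for a series with
$g(1)<\infty$ it is equivalent to $g\in\cP$. In types B, C, D we have
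$g(1)\le g(x_1)<\infty$. In type A we apply the equivalence to $g(x_1z)$, since
both the condition and the set $\cP$ are invariant under rescaling of $z$.
\end{proof}

\section{Inequalities for symplectic and orthogonal Schur functions}\label{s3}

In this section we regard $\chi_\lambda$ as a function of variables $y_i$. In
type A these are $y_i=z_i>0$. In types B, C, D they are $y_i=y(z_i)\ge0$ with
$z_i\ge1$, and $p_l$ is a monic polynomial of degree $l$ in $y$. In all cases
$\chi_\lambda>0$.

\begin{Lemma}\label{le:wronski}
Let $f(a,b)$ be the function $\chi_\lambda$ with two of its variables equal to
$a$ and $b$ and the others fixed. For $a\ne b$,
\begin{equation}\label{e:wronski}
\partial_a\partial_b\log f(a,b)
=\frac1{(a-b)^2}\bigg(\frac{f(a,a)f(b,b)}{f(a,b)^2}-1\bigg)
\ge-\frac1{(a-b)^2}.
\end{equation}
\end{Lemma}

\begin{proof}
By continuity we may assume that the fixed variables are distinct. Column
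operations in \eqref{e:A} or \eqref{e:BCD} produce two columns that vanish at
all of them. This gives
\[
(b-a)f(a,b)=D(a,b):=u(a)v(b)-u(b)v(a)
\]
for two Laurent polynomials $u$ and $v$. Put $W=uv'-u'v$, so that
$f(a,a)=W(a)$. Expanding the products gives
$D\,\partial_a\partial_bD-\partial_aD\,\partial_bD=W(a)W(b)$. Hence
$\partial_a\partial_b\log|D|=W(a)W(b)/D^2$, and \eqref{e:wronski} follows.
\end{proof}

\begin{Lemma}\label{le:fkg}
In type A one has $\partial_a\partial_b\log f(a,b)\le0$, and hence
$f(a,a)f(b,b)\le f(a,b)^2$.
\end{Lemma}

\begin{proof}
Take $a$ as the first variable and $b$ as the last. The Gelfand--Tsetlin
patterns with top row $\lambda\in\V_n$ form a finite distributive lattice under
the entrywise order. The weight of a pattern is the exponential of a linear
function of its entries, so the FKG inequality~\cite{FKG} applies. The exponent
$|\lambda^{(1)}|$ of $a$ is an increasing function of the pattern, and the
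exponent $|\lambda|-|\lambda^{(n-1)}|$ of $b$ is decreasing. Their covariance,
which equals $ab\,\partial_a\partial_b\log f$, is therefore nonpositive.
\end{proof}

For ordinary Schur functions the next statement appears in~\cite{KhT}.

\begin{Lemma}\label{le:mono}
In types B, C, D, let $\lambda,\mu\in\V_n$ with $\lambda_j\ge\mu_j$ for all $j$.
Then $\chi_\lambda/\chi_\mu$ is nondecreasing in each variable.
\end{Lemma}

\begin{proof}
It suffices to treat the case where $\lambda$ is $\mu$ with one box added.
Index the characters by the sets $L=\{\lambda_j+n-j\}$ and
$K=\{\mu_j+n-j\}$, and let $w$ denote the last $n-1$ variables. The
Desnanot--Jacobi identity for the determinant with columns $L\cup K$ and rows
$(a,b,w)$ gives
\[
\chi_K(a,w)\chi_L(b,w)-\chi_K(b,w)\chi_L(a,w)
=(b-a)\,\chi_{L\cup K}(a,b,w)\,\chi_{L\cap K}(w).
\]
The right side is nonnegative for $b\ge a$.
\end{proof}

\begin{Lemma}\label{le:schur}
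In types B, C, D, for $\lambda\in\V_{N+k}$ and $\mu\in\V_N$ one has
\[
\chi_{\lambda/\mu}(z_1,\dots,z_k)=\sum_\tau c^\lambda_{\mu\tau}\,
{\rm s}_\tau\big(y(z_1),\dots,y(z_k)\big),\qquad c^\lambda_{\mu\tau}\ge0,
\]
where $\tau$ runs over partitions with at most $k$ parts. Here $N,k\ge1$.
\end{Lemma}

\begin{proof}
By restriction to a product of two classical groups, $\chi_{\lambda/\mu}$ is a
character of ${\rm Sp}(2k)$ in type C and of ${\rm SO}(2k)$ in types B and D. It
is invariant under each inversion $z_i\mapsto z_i^{-1}$. So it is a nonnegative
combination of the ${\rm sp}_\rho$ or of the ${\rm o}_\rho$. By \eqref{e:BCD}
and the Cauchy--Binet formula, it remains to show in types C and D that the
matrix $P=([y^j]p_l)_{l,j\ge0}$ has nonnegative minors.

The recurrence for the $p_l$ gives
\[
\sum_{l\ge0}p_ls^l=d(s)\sum_{j\ge0}y^j\big(s\,e(s)\big)^j,\qquad
e(s)=\frac1{(1-s)^2},
\]
with $d(s)=e(s)$ in type C and $d(s)=(1+s)/(1-s)$ in type D. Let $T_d$ and $T_e$
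be the lower triangular Toeplitz matrices of $d$ and $e$, and let $I_r$ be the
identity matrix of size $r$. Then
$P=T_d\,(I_1\oplus T_e)(I_2\oplus T_e)\cdots$. The Toeplitz matrices of $1+s$
and $1/(1-s)$ have nonnegative minors, so the same holds for every factor and
for $P$.
\end{proof}

\section{Multiplicative boundaries for divergent weights}\label{s4}

Throughout this section we assume that $\sum_t\eta_t=\infty$. We treat the
Schur functions first, and then pass to the symplectic and orthogonal ones.

\subsection{Schur functions}

\begin{Proposition}\label{pr:A}
In type A every extreme system is multiplicative.
\end{Proposition}

\begin{proof}
For a constant sequence this is Theorem~\ref{th:classical} after rescaling. We
therefore assume that the open interval $X=(\inf x_t,\sup x_t)$ is nonempty. By
Lemma~\ref{le:general} we can choose $\lambda(n)\in\V_n$ with
$\Lambda^n_N(\lambda(n),\cdot)\to M_N$ for all $N$. Write $F_n=F_{\lambda(n)}$.

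\emph{Step 1: $F_n\to\Phi_N$ on $X^N$, with all derivatives.} Call a point
$z\in(0,\infty)^N$ good if $F_n(z)$ is bounded in $n$. The point
$(x_1,\dots,x_N)$ is good. The set of good points is invariant under
permutations, and is convex in logarithmic coordinates by H\"older's
inequality. By Lemma~\ref{le:fkg},
\[
F_n(z_2,z_2,z_3,\dots)\le
\frac{F_n(z_1,z_2,z_3,\dots)^2}{F_n(z_1,z_1,z_3,\dots)},
\]
and the denominator is bounded below by Lemma~\ref{le:limit}. So a good point
stays good when one coordinate is replaced by a copy of another.

Let $B_N$ be the smallest closed interval containing $x_1,\dots,x_N$. By
copying we reach all vertices of the cube $B_N^N$, so the whole cube is good.
For $N'\ge N$ and $z\in B_{N'}^N$, the point $(z,x_{N+1},\dots,x_{N'})$ lies in
$B_{N'}^{N'}$. Thus every point of $X^N$ is good, and Lemma~\ref{le:limit}
applies.

\emph{Step 2: a sum rule.} Fix $c\in X$. One of the sums
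$\sum_{x_t\ge c}x_t^{-1}$ and $\sum_{x_t\le c}x_t$ diverges. Inverting all
variables and replacing $\lambda$ by $(-\lambda_n,\dots,-\lambda_1)$ exchanges
the two, so we may assume that the first diverges. Choose $a<b<c$ in $X$. Fix
$N\ge2$ and $z_3,\dots,z_N\in[a,b]$, and put
\[
T_n=\{t\colon N<t\le n,\ x_t\ge c\}.
\]
For $t\in T_n$ let $\ell_{n,t}(u,v,w)$ be the logarithm of
${\rm s}_{\lambda(n)}$ at the point
$(u,v,z_3,\dots,z_N,x_{N+1},\dots,x_n)$ with $x_t$ replaced by $w$. This
function is symmetric in $u,v,w$. For $v\in[a,b]$ define
\[
d_{n,t}(v)=2\ell_{n,t}(a,v,x_t)-\ell_{n,t}(a,v,a)-\ell_{n,t}(x_t,v,x_t)
=-\iint_{[a,x_t]^2}\partial_u\partial_w\ell_{n,t}(u,v,w)\,{\rm d}u\,{\rm d}w.
\]
By Lemma~\ref{le:fkg} the integrand is nonpositive, so $d_{n,t}(v)\ge0$.

Since ${\rm s}={\rm s}_{\lambda(n)}$ is homogeneous, the sum
$\sum_iz_i\partial_i\log{\rm s}$ is constant. Differentiation in $z_1$ gives
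\[
\sum_{t=2}^n\big(-z_t\,\partial_1\partial_t\log{\rm s}\big)
=\partial_1\big(z_1\partial_1\log{\rm s}\big).
\]
Evaluate this at $(a,v,z_3,\dots,z_N,x_{N+1},\dots,x_n)$. The right side is
bounded in $n$ by Step~1, and all terms on the left are nonnegative. By
\eqref{e:wronski}, the term with index $t\in T_n$ equals
$x_t\big(1-{\rm e}^{-d_{n,t}(v)}\big)/(x_t-a)^2$. Hence
\begin{equation}\label{e:sumrule}
\sup_n\sum_{t\in T_n}\frac{1-{\rm e}^{-d_{n,t}(v)}}{x_t}<\infty .
\end{equation}
Now fix $v,v'\in[a,b]$. Since $\sum_{t\in T_n}x_t^{-1}\to\infty$, adding the
bounds \eqref{e:sumrule} for $v$ and $v'$ shows that there are
$t=t(n)\in T_n$ with
\begin{equation}\label{e:small}
d_{n,t}(v)+d_{n,t}(v')\longrightarrow0 .
\end{equation}

\emph{Step 3: factorization.} Fix $u\in[a,b]$ and put
$r_n(v,w)=\ell_{n,t}(u,v,w)-\ell_{n,t}(a,v,w)$, with $t=t(n)$. The rectangle
$[a,u]\times[v',x_t]$ lies in $[a,x_t]^2$, so
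\[
0\le r_n(v,v')-r_n(v,x_t)\le d_{n,t}(v).
\]
The same holds with $v$ and $v'$ exchanged, and $r_n(v,v')=r_n(v',v)$. By
\eqref{e:small} we get $r_n(v,x_t)-r_n(v',x_t)\to0$. On the other hand,
\[
r_n(v,x_t)=\log\frac{F_n(u,v,z_3,\dots,z_N)}{F_n(a,v,z_3,\dots,z_N)} .
\]
Thus on $[a,b]^N$ the ratio
$\Phi_N(u,z_2,\dots,z_N)/\Phi_N(a,z_2,\dots,z_N)$ does not depend on $z_2$. By
symmetry it depends on none of $z_2,\dots,z_N$. So $\Phi_N$ is proportional to
$\prod_i\Phi_N(z_i,a,\dots,a)$ on $[a,b]^N$, and therefore as a Laurent series.
\end{proof}

\subsection{Symplectic and orthogonal Schur functions}

We now work in types B, C, D. Weights that accumulate at $1$ are handled by a
variant of the classical de Finetti argument.

\begin{Proposition}\label{pr:one}
If $\liminf x_t=1$, then every extreme system is multiplicative.
\end{Proposition}

\begin{proof}
There are indices $t_1<t_2<\cdots$ with $x_{t_1}\ge x_{t_2}\ge\cdots$. For
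$u,z_1,\dots,z_N$ on the unit circle and $t>N$, consider the random variables
\[
Y=\frac{\chi_{\lambda^{(N)}}(z_1,\dots,z_N)}{\chi_{\lambda^{(N)}}(x_1,\dots,x_N)},
\qquad
Y_t=\frac{\chi_{\lambda^{(t)}/\lambda^{(t-1)}}(u)}
{\chi_{\lambda^{(t)}/\lambda^{(t-1)}}(x_t)} .
\]
Both have modulus at most $1$. By the branching rule,
\begin{gather*}
\E[Y]=\Phi_N(z_1,\dots,z_N),\qquad
\E[Y_t]=g_t(u):=\Phi_t(x_1,\dots,x_{t-1},u),\\
\E[YY_t]=\Phi_t(z_1,\dots,z_N,x_{N+1},\dots,x_{t-1},u).
\end{gather*}
The tail $\sigma$-field is trivial, so $\E[YY_t]-\E[Y]\,\E[Y_t]\to0$. Since
$\E[YY_t]$ is symmetric in $z_1$ and $u$, we obtain
\begin{equation}\label{e:swap}
\Phi_N(z_1,z_2,\dots,z_N)\,g_t(1)-\Phi_N(1,z_2,\dots,z_N)\,g_t(z_1)
\longrightarrow0 .
\end{equation}

Both $g_{t_k}(1)$ and $g_{t_1}(1)$ are values of $\Phi_{t_k}$. The arguments of
the first are obtained from those of the second by a permutation and by
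replacing $x_{t_k}$ with $x_{t_1}\ge x_{t_k}$. Hence
$g_{t_k}(1)\ge g_{t_1}(1)>0$, and we may divide \eqref{e:swap} by $g_t(1)$
along $t=t_k$. The case $N=1$ shows that
$g_{t_k}(z)/g_{t_k}(1)\to h(z):=\Phi_1(z)/\Phi_1(1)$. The general case gives
$\Phi_N(z_1,\dots,z_N)=h(z_1)\Phi_N(1,z_2,\dots,z_N)$. By symmetry $\Phi_N$ is
proportional to $\prod_ih(z_i)$.
\end{proof}

\begin{Proposition}\label{pr:transfer}
If $\liminf x_t>1$, then every extreme system is multiplicative.
\end{Proposition}

\begin{proof}
Put $y_t=y(x_t)$, and choose $N_0\ge1$ such that $\inf_{t>N_0}y_t>0$. Since
$y_t\le x_t$, we have $\sum_{t>N}\min(y_t,y_t^{-1})=\infty$ for all $N\ge N_0$.
By Proposition~\ref{pr:A} and Lemma~\ref{le:mult}, the boundary of the graph of
type A with weights $y_{N+1},y_{N+2},\dots$ is the set $\Omega_N$ of all
$g\in\cP$ of type A that are finite at these weights. Note that
$\Omega_N\subset\Omega_{N+1}$.

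Let $\varphi$ be an extreme system. For $N\ge N_0$ and $\mu\in\V_N$, define
\[
\Psi^{N,\mu}_k(u_1,\dots,u_k)=\sum_{\lambda\in\V_{N+k}}\varphi_{N+k}(\lambda)
\,\chi_{\lambda/\mu}(z_1,\dots,z_k),\qquad u_j=y(z_j).
\]
By Lemma~\ref{le:schur} this is a nonnegative combination of Schur functions in
the $u_j$. The branching rule and \eqref{e:harm} give
$\Psi^{N,\mu}_0=\varphi_N(\mu)$ and
\begin{align}
&\Psi^{N,\mu}_{k+1}(u_1,\dots,u_k,y_{N+k+1})=\Psi^{N,\mu}_k(u_1,\dots,u_k),
\label{e:psi1}\\
&\Psi^{N,\mu}_{k+1}(y_{N+1},u_1,\dots,u_k)=\sum_{\lambda\in\V_{N+1}}
\chi_{\lambda/\mu}(x_{N+1})\,\Psi^{N+1,\lambda}_k(u_1,\dots,u_k).\label{e:psi2}
\end{align}
By \eqref{e:psi1}, the sequence $\Psi^{N,\mu}$ is $\varphi_N(\mu)$ times a
coherent system of type A. So there is a unique measure $m_{N,\mu}$ on
$\Omega_N$, of mass $\varphi_N(\mu)$, such that
\begin{equation}\label{e:psi3}
\Psi^{N,\mu}_k(u_1,\dots,u_k)=\int\prod_{j=1}^k\frac{g(u_j)}{g(y_{N+j})}\,
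m_{N,\mu}({\rm d}g)\qquad\text{for all }k.
\end{equation}
Substitute \eqref{e:psi3} into \eqref{e:psi2}. Uniqueness of the representing
measure on $\Omega_{N+1}$ yields
\[
m_{N,\mu}=\sum_{\lambda\in\V_{N+1}}\chi_{\lambda/\mu}(x_{N+1})\,m_{N+1,\lambda}.
\]
Thus, for each Borel set $E$, the numbers $m_{N,\mu}(E)$ satisfy the recurrence
in \eqref{e:harm}. We extend them to $N<N_0$ by the same recurrence. They are
bounded by $\varphi_N(\mu)$, and $\varphi$ is extreme, so they are proportional
to $\varphi_N(\mu)$. Hence $m_{N,\mu}=\varphi_N(\mu)\,m$ for a probability
measure $m$ that depends on neither $N$ nor $\mu$.

Taking $k=1$ in \eqref{e:psi3}, we find a function $h_N$ such that
\[
\sum_{\lambda\in\V_{N+1}}\varphi_{N+1}(\lambda)\chi_{\lambda/\mu}(z)
=\varphi_N(\mu)h_N(z)\qquad\text{for all }\mu\in\V_N\text{ and }
1\le z\le x_{N+1}.
\]
Since $x_{N+1}>1$, this is an identity of Laurent series. Therefore
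\[
\Phi_{N+1}(z_1,\dots,z_{N+1})=\Phi_N(z_1,\dots,z_N)\,h_N(z_{N+1}).
\]
The left side is symmetric, so it is proportional to $\prod_ih_N(z_i)$.
\end{proof}

Propositions~\ref{pr:A}, \ref{pr:one} and \ref{pr:transfer}, together with
Lemma~\ref{le:mult}, give the first half of the classification.

\begin{Theorem}\label{th:div}
Suppose that $\sum_t\min(x_t,x_t^{-1})=\infty$. In each of the types
A, B, C, D, the extreme coherent systems are exactly
\[
\Phi_N(z_1,\dots,z_N)=\prod_{i=1}^N\frac{g(z_i)}{g(x_i)},
\]
where $g\in\cP$ is finite at every $x_t$. Two such functions give the same
system only if they are proportional.
\end{Theorem}

\section{Frozen Gelfand--Tsetlin patterns for convergent weights}\label{s5}

We now assume that $\sum_t\eta_t<\infty$. Following~\cite{Go,CG}, we number the
parts of $\lambda$ so that they can stabilize as the level grows. Let
\[
S_+=\{t\colon x_t\ge1\},\qquad S_-=\{t\colon x_t<1\},\qquad
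n_\pm=\big|S_\pm\cap\{1,\dots,n\}\big|.
\]
For $\lambda\in\V_n$ put
\[
\lambda_{(i)}=\lambda_{n_++1-i},\qquad -n_-<i\le n_+ .
\]
In types B, C, D the set $S_-$ is empty and $\lambda_{(i)}$ is the $i$th
smallest part. For $m\le n$, let $\lambda^{[m]}\in\V_m$ consist of the parts
$\lambda_{(i)}$ with $-m_-<i\le m_+$. So $\lambda^{[n-1]}$ is $\lambda$ without
its largest part if $x_n\ge1$, and without its smallest part if $x_n<1$.

Let $\mathcal N$ be the set of weakly increasing integer sequences
$\nu=(\nu_i)$ indexed by the integers $i$ with $-|S_-|<i\le|S_+|$, subject to
$\nu_1\ge0$ in types B, C, D. For $\nu\in\mathcal N$, define
$\nu^{[n]}\in\V_n$ by $\nu^{[n]}_{(i)}=\nu_i$.

Fix $R\ge1$ so large that the finite set $I=\{t\colon R^{-1}\le x_t\le R\}$ is
nonempty. Define the \emph{window}
\[
W=\{i\colon -|I\cap S_-|<i\le|I\cap S_+|\}.
\]
The windows exhaust the index set of $\mathcal N$ as $R\to\infty$. For
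$n\ge\max I$ and $\lambda\in\V_n$, let $\lambda_W$, $\lambda_>$ and $\lambda_<$
consist of the parts $\lambda_{(i)}$ with $i$ in, above and below $W$. Put
\[
\chi^L_\lambda={\rm s}_{\lambda_>}(x_t\colon t\le n,\ x_t>R)\;
\chi_{\lambda_W}(x_t\colon t\in I)\;
{\rm s}_{\lambda_<}(x_t\colon t\le n,\ x_t<R^{-1}).
\]
The last factor is absent in types B, C, D. We start with four lemmas.

\begin{Lemma}\label{le:levi}
There is a constant $C_R$ such that, for all $n\ge\max I$ and $\lambda\in\V_n$,
\begin{equation}\label{e:levi}
\chi^L_\lambda\le\chi_\lambda(x_1,\dots,x_n)\le C_R\,\chi^L_\lambda .
\end{equation}
In types B, C, D, choose $w\in\mathbb Z^n$ with probability proportional to
$x^w[z^w]\chi_\lambda$. Then $|\lambda_>|-\sum_{t\notin I}w_t$ is nonnegative
and has mean at most $C_R$.
\end{Lemma}

\begin{proof}
Let $V$ be the module with character $\chi_\lambda$. The blocks of variables in
$\chi^L_\lambda$ determine a parabolic subalgebra, and $\chi^L_\lambda$ is the
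character of the top Levi component $V^0\subset V$. For the roots $\alpha$ of
the nilradical, the numbers $x^{-\alpha}$ have the following forms, where
$i\in I$:
\begin{itemize}
\item in type A, $x_i/x_t$, $x_s/x_i$ and $x_s/x_t$, with $x_t>R$ and
$x_s<R^{-1}$;
\item in types B, C, D, some of $x_i^{\pm1}/x_t$, $1/(x_sx_t)$ and $1/x_t$,
with $x_s,x_t>R$.
\end{itemize}
Each of them is less than $1$, and their sum over all indices converges. So
$\prod_\alpha(1-x^{-\alpha})^{-1}$ and $\sum_\alpha(x^\alpha-1)^{-1}$ are
bounded independently of $n$.

Let $\mathfrak u^-$ be the opposite nilradical, with root vectors $f_\alpha$.
The Poincar\'e--Birkhoff--Witt filtration makes ${\rm gr}\,V$ a quotient of the
free module $S(\mathfrak u^-)\otimes V^0$. This proves \eqref{e:levi}. Choose
a weight basis $(v_k)$ of $V^0$ and a monomial order on the free module. The
standard monomials $\prod_\alpha f_\alpha^{s_\alpha}v_k$ form a weight basis of
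${\rm gr}\,V$, and this set is closed under decreasing any $s_\alpha$. Give each
basis vector of weight $w$ probability proportional to $x^w$. Conditionally on
$k$ and the other exponents, $s_\alpha$ is a truncated geometric variable with
ratio $x^{-\alpha}$. Thus $\E[s_\alpha]\le(x^\alpha-1)^{-1}$. Finally,
$|\lambda_>|-\sum_{t\notin I}w_t$ lies between $0$ and
$2\sum_\alpha s_\alpha$.
\end{proof}

\begin{Lemma}\label{le:freeze}
There are $C$ and $t_0$, depending on $R$, such that for all $t\ge t_0$ and
$\lambda\in\V_t$,
\[
\sum_{\mu\colon\mu_W\ne\lambda_W}\Lambda^t_{t-1}(\lambda,\mu)\le C\eta_t .
\]
\end{Lemma}

\begin{proof}
Let $m=|I|$ and $K=1+\sum_{i\in I}(x_i+x_i^{-1})$. Take $t_0>\max I$ such that
$\eta_t\le1/(2K)$ for $t\ge t_0$. Given $\mu$ with
$\chi_{\lambda/\mu}\ne0$, let $\mu'$ be obtained from $\mu$ by replacing
$\mu_W$ with $\lambda_W$. Put $d=\sum_{i\in W}|\mu_{(i)}-\lambda_{(i)}|$. We
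claim that $\mu'\in\V_{t-1}$ and
\begin{equation}\label{e:step}
\chi_{\lambda/\mu}(x_t)\le2^{m+1}\eta_t^{\,d}\,\chi_{\lambda/\mu'}(x_t).
\end{equation}

In type A, each $\mu_j$ in the window is replaced by $\lambda_{j+1}$ if
$x_t\ge1$, and by $\lambda_j$ if $x_t<1$. Interlacing is preserved, and
$\chi_{\lambda/\mu}(x_t)=\eta_t^{\,d}\chi_{\lambda/\mu'}(x_t)$. In types
B, C, D we have $\mu'_j=\lambda_{j+1}$ for $j\ge t-m$. The inequality
$a_{t-m}\ge0$ gives $\mu_{t-m-1}\ge\lambda_{t-m+1}$, so $\mu'$ is a partition
and its numbers $a_j$ are nonnegative. Only the last $m+1$ factors of
\eqref{e:one} change, and the degree increases by $d$ according to
\eqref{e:deg}. Since $x_t\ge2$, this proves \eqref{e:step}.

If $\beta,\beta'\in\V_m$ differ by one box, then the module of $\beta$ occurs in
the tensor product of the module of $\beta'$ with the vector representation or
its dual. Hence $\chi_\beta\le K\chi_{\beta'}$ at $(x_i)_{i\in I}$. We can pass
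from $\mu_W$ to $\lambda_W$ in $d$ such steps, through their entrywise minimum.
By \eqref{e:levi},
\[
\chi_\mu(x_1,\dots,x_{t-1})\le C_RK^d\,\chi_{\mu'}(x_1,\dots,x_{t-1}).
\]
Together with \eqref{e:step} this gives
$\Lambda^t_{t-1}(\lambda,\mu)\le
2^{m+1}C_R(K\eta_t)^d\Lambda^t_{t-1}(\lambda,\mu')$. The sequence $\mu$ is
determined by $\mu'$ and the vector $e=\mu_W-\lambda_W$. So the sum in the lemma
is at most
\[
2^{m+1}C_R\sum_{e\in\mathbb Z^m\setminus\{0\}}(K\eta_t)^{|e_1|+\dots+|e_m|}
\le C\eta_t .\qedhere
\]
\end{proof}

By the Borel--Cantelli lemma, for every coherent system the limits
\begin{equation}\label{e:frozen}
\nu_i=\lim_{n\to\infty}\lambda^{(n)}_{(i)}
\end{equation}
exist almost surely and define a random element of $\mathcal N$. In types
B, C, D a part can move in either direction at a given step. The next lemma
shows that eventually no part increases.

\begin{Lemma}\label{le:up}
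In types B, C, D, for every coherent system, almost surely
$\lambda^{(n)}_{(i)}\ge\nu_i$ for all large $n$ and all $i\le n$.
\end{Lemma}

\begin{proof}
Given the pattern, choose independent integers $w_t$ such that $w_t=w$ has
probability proportional to
$x_t^{w}[z^{w}]\chi_{\lambda^{(t)}/\lambda^{(t-1)}}(z)$. By the branching rule,
given $\lambda^{(n)}$ the vector $(w_1,\dots,w_n)$ has the law in
Lemma~\ref{le:levi}. Hence, for $n\ge\max I$, the integers
\[
\Delta_n=\big|\lambda^{(n)}_>\big|-\sum_{t\le n,\ t\notin I}w_t
\]
are nonnegative and satisfy $\E[\Delta_n]\le C_R$. Let $n>\max I$, and write
$m=|I|$, $\lambda=\lambda^{(n)}$ and $\mu=\lambda^{(n-1)}$. By \eqref{e:deg} we
have $w_n\le\lambda_{(n)}-\sum_{i<n}|\lambda_{(i)}-\mu_{(i)}|$. Therefore
\[
\Delta_n-\Delta_{n-1}\ge\sum_{m<i<n}\big(\lambda_{(i)}-\mu_{(i)}\big)
+\sum_{i<n}\big|\lambda_{(i)}-\mu_{(i)}\big| .
\]
The right side is nonnegative, and it is at least $1$ if
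$\lambda_{(i)}>\mu_{(i)}$ for some $i<n$. Since $\E[\Delta_n]$ is bounded, this
happens for only finitely many $n$, almost surely. From then on every part is
nonincreasing in $n$, and so is at least its limit.
\end{proof}

Let $Z_N=(0,\infty)^N$ in type A, and $Z_N=\prod_{i\le N}[x_i,\infty)$ in types
B, C, D.

\begin{Lemma}\label{le:delete}
For each $z\in Z_N$ there are $C$ and $n_0>N$ such that, for all $n\ge n_0$ and
$\lambda\in\V_n$,
\[
\log F_\lambda(z)-\log F_{\lambda^{[n-1]}}(z)\le C\eta_n .
\]
In type A the same bound holds for the absolute value of the left side.
\end{Lemma}

\begin{proof}
Use the variables $y_i$ of Section~\ref{s3}, and suppose first that $x_n\ge1$.
As a function of its last variable $b$, the character $\chi_\lambda$ has leading
term $b^{\lambda_1}\chi_{\lambda^{[n-1]}}$. Let $b_n$ be the value of $b$ that
corresponds to $x_n$, and let $a<b_n$ be one of the first $N$ variables.
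Integrating \eqref{e:wronski} over $b\in[b_n,\infty)$ gives
\[
\partial_a\log\chi_\lambda\big|_{b=b_n}
-\partial_a\log\chi_{\lambda^{[n-1]}}\le\frac1{b_n-a}.
\]
In type A the left side is also nonnegative, by Lemma~\ref{le:fkg}. Now move
from $(x_1,\dots,x_N)$ to $z$, one coordinate at a time. In types B, C, D every
coordinate increases, so the upper bound suffices. Along the way $a$ stays in a
bounded set, so $(b_n-a)^{-1}\le C'\eta_n$ for large $n$. Integration gives the
claim. The case $x_n<1$ occurs only in type A, and follows by inverting all
variables.
\end{proof}

We can now give the second half of the classification.

\begin{Theorem}\label{th:conv}
Suppose that $\sum_t\min(x_t,x_t^{-1})<\infty$. In each of the types
A, B, C, D and for every $\nu\in\mathcal N$, the limits
\begin{equation}\label{e:phinu}
\Phi^\nu_N(z_1,\dots,z_N)=\lim_{n\to\infty}
\frac{\chi_{\nu^{[n]}}(z_1,\dots,z_N,x_{N+1},\dots,x_n)}
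{\chi_{\nu^{[n]}}(x_1,\dots,x_n)}
\end{equation}
exist locally uniformly on $(\mathbb C^\times)^N$ and form a coherent system.
Its random pattern satisfies $\lambda^{(n)}_{(i)}\to\nu_i$ almost surely for all
$i$. The map $\nu\mapsto\Phi^\nu$ is a bijection from $\mathcal N$ onto the set
of extreme systems.
\end{Theorem}

\begin{proof}
\emph{Existence.} Let $z\in Z_N$. In type A, Lemma~\ref{le:delete} shows that
$\log F_{\nu^{[n]}}(z)$ is a Cauchy sequence. In types B, C, D it shows that
$\log F_{\nu^{[n]}}(z)+C\sum_{t>n}\eta_t$ is eventually nonincreasing, and this
sequence is nonnegative. So the limit \eqref{e:phinu} exists on $Z_N$. In
particular $F_{\nu^{[n]}}$ is pointwise bounded on $(0,\infty)^N$; in types
B, C, D this uses monotonicity and invariance under inversions.

Next we show that the measures $\Lambda^n_N(\nu^{[n]},\cdot)$ are tight. Put
$x=(x_1,\dots,x_N)$. For $\mu\in\V_N$, the value $\chi_\mu(x)$ lies between its
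largest monomial and $\chi_\mu(1,\dots,1)$ times that monomial. Let $x'$ be $x$
with a largest coordinate doubled, and in type A let $x''$ be $x$ with a
smallest coordinate halved. Then
\[
\frac{\chi_\mu(x')}{\chi_\mu(x)}\ge\frac{2^{\mu_1}}{\chi_\mu(1,\dots,1)},\qquad
\frac{\chi_\mu(x'')}{\chi_\mu(x)}\ge\frac{2^{-\mu_N}}{\chi_\mu(1,\dots,1)} .
\]
The dimension $\chi_\mu(1,\dots,1)$ grows polynomially in $\mu$. So the bounds
on $F_{\nu^{[n]}}(x')$ and $F_{\nu^{[n]}}(x'')$ give tightness, by Markov's
inequality.

Every subsequence thus has a further subsequence along which these measures
converge in total variation for all $N$, and the limit is a coherent system. By
Lemma~\ref{le:limit} its series $\Phi_N$ equal the limits \eqref{e:phinu} on
$Z_N$, so it does not depend on the subsequence. Hence the whole sequence
converges. The same lemma gives convergence on $(\mathbb C^\times)^N$.

\emph{The limit of the pattern.} Fix a window $W$. By Lemma~\ref{le:freeze}, for
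$n\ge t\ge t_0$ the measure $\Lambda^n_t(\nu^{[n]},\cdot)$ gives mass at most
$C\sum_{s>t}\eta_s$ to those $\mu$ whose window differs from that of $\nu$. This
bound passes to the limit $n\to\infty$. So under $\Phi^\nu$ the limit
\eqref{e:frozen} equals $\nu$ almost surely. In particular
$\nu\mapsto\Phi^\nu$ is injective.

\emph{Every extreme system occurs.} Let $\Phi$ be extreme. Choose a realization
$(\lambda^{(n)})$ of its pattern such that the convergence in
Lemma~\ref{le:general}(i) holds and the limit $\nu$ in \eqref{e:frozen} exists.
In types B, C, D we also require the conclusion of Lemma~\ref{le:up}. For fixed
$m$ and all large $n$ we have $(\lambda^{(n)})^{[m]}=\nu^{[m]}$. By
Lemma~\ref{le:delete}, for $z\in Z_N$ and large $m$,
\[
\limsup_{n\to\infty}\log F_{\lambda^{(n)}}(z)
\le\log F_{\nu^{[m]}}(z)+C\sum_{t>m}\eta_t .
\]
Letting $m\to\infty$ gives $\limsup_nF_{\lambda^{(n)}}(z)\le\Phi^\nu_N(z)$. In
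type A the same lemma gives the matching lower bound. In types B, C, D,
Lemmas~\ref{le:up} and~\ref{le:mono} give
$F_{\lambda^{(n)}}(z)\ge F_{\nu^{[n]}}(z)$ for large $n$, which again gives the
lower bound. Thus $F_{\lambda^{(n)}}\to\Phi^\nu_N$ on $Z_N$, and
$\Phi=\Phi^\nu$ by Lemma~\ref{le:limit}.

\emph{Every $\Phi^\nu$ is extreme.} Write $\Phi^\nu$ as a mixture of extreme
systems, each of which is some $\Phi^{\nu'}$. The law of $\nu'$ is the law of the
limit \eqref{e:frozen} under $\Phi^\nu$, which is concentrated at $\nu$.
\end{proof}

The two regimes are indeed different.

\begin{Corollary}\label{cor:sharp}
In each of the types A, B, C, D, all extreme systems are multiplicative if and
only if $\sum_t\min(x_t,x_t^{-1})=\infty$.
\end{Corollary}

\begin{proof}
One direction is Theorem~\ref{th:div}. Suppose that the series converges. For
$0<\beta\le\frac14$ take $g=1+\beta z$ in type A and $g=1+\beta y(z)$ otherwise.
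These give uncountably many multiplicative systems, and their patterns have all
parts in $\{0,1\}$. Only countably many $\nu\in\mathcal N$ have all terms in
$\{0,1\}$. By Theorem~\ref{th:conv}, some of these systems are not extreme. By
Lemma~\ref{le:mult}(i), some extreme system is not multiplicative.
\end{proof}

\begin{Remark}
The transition can be seen on a single column. The dual Cauchy identity gives
\[
{\rm sp}_{(1^n)}(z_1,\dots,z_n)=\frac2\pi\int_0^\pi
\prod_{i=1}^n\big(z_i+z_i^{-1}+2\cos\theta\big)\sin^2\theta\,{\rm d}\theta .
\]
So $F_{(1^n)}$ is an average of the products
$\prod_{i\le N}g_\theta(z_i)/g_\theta(x_i)$, where
$g_\theta(z)=z+z^{-1}+2\cos\theta$. The averaging measure is proportional to
$\prod_{t\le n}\big(g_\theta(x_t)/g_0(x_t)\big)\sin^2\theta\,{\rm d}\theta$. If
$\sum_tx_t^{-1}=\infty$, it concentrates at $\theta=0$ and the limit is
multiplicative. If $\sum_tx_t^{-1}<\infty$, it converges to a measure with a
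density, and the limit is the extreme system $\Phi^{(1,1,\dots)}$.
\end{Remark}

\begin{Remark}
Constant weights fall under Theorem~\ref{th:div}, and the geometric weights
of~\cite{Go,CG} under Theorem~\ref{th:conv}. The same problem can be posed for
Macdonald and Koornwinder polynomials. Lemmas~\ref{le:wronski}
and~\ref{le:mono} rely on the determinantal form of the characters, so our proof
does not cover these deformations.
\end{Remark}

\end{document}
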